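# Mixing and circle counting for Kleinian groups with infinite Bowen–Margulis–Sullivan measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mixing, orbit counting and circle counting theorems of Roblin and of Oh–Shah assume a finite Bowen–Margulis–Sullivan measure. We remove this assumption for discrete groups of isometries of $\mathbb H^{n+1}$ with critical exponent $\delta>n/2$. For every such group, all limit distributions of orbits are conformal. For every such group of divergence type, orbits equidistribute and the geodesic flow is locally mixing. In particular, an ergodic geodesic flow on a hyperbolic manifold is always ratio mixing. We deduce a circle counting theorem and show that its threshold $\delta>1$ is sharp. For finitely generated groups with asymptotically periodic degenerate ends, we obtain the law $cT^2(\log T)^{-3/2}$. We also construct a finitely generated group whose circles have no asymptotic distribution.

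## 1. Introduction

Let $X=\mathbb H^{n+1}$, $\bar X=X\cup S^n$ and $G=\operatorname{Isom}^+(X)$. Let $\Gamma<G$ be discrete and non-elementary, with limit set $\Lambda$, and put $\Omega=S^n\setminus\Lambda$. Fix $o\in X$ and write
$$|\gamma|=d(o,\gamma o),\qquad N(x,y,R)=\#\{\gamma: d(x,\gamma y)\le R\},\qquad N(R)=N(o,o,R).$$
The critical exponent is $\delta=\limsup R^{-1}\log N(R)$. The group is of *divergence type* if $\sum e^{-\delta|\gamma|}=\infty$.

The function $b_z(x)=d(x,z)-d(o,z)$ extends continuously to $z\in\bar X$. A finite measure $\nu$ on $S^n$ is *conformal* if $\gamma_*\nu=e^{-\delta b_\xi(\gamma o)}\nu$ for all $\gamma\in\Gamma$.

For a family $\mathcal P$ of circles in $\mathbb C$, let $N_T(\mathcal P,E)$ count those that meet $E$ and have curvature less than $T$. Oh and Shah [OS] asked when $N_T(\mathcal P,E_1)/N_T(\mathcal P,E_2)$ converges.

### 1.1 Previous results

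Suppose the Bowen–Margulis–Sullivan (BMS) measure is finite. Then Roblin [Ro] proved local mixing and equidistribution of orbits, and Winter [Wi] treated the frame flow. Oh and Shah proved that $N_T(\mathcal P,E)\sim c\,\omega(E)T^\delta$ for invariant packings of finite skinning size. See [Oh] for a recent survey.

If the BMS measure is infinite, Roblin's theorem gives only $N(R)=o(e^{\delta R})$. This case includes every finitely generated geometrically infinite Kleinian group. The best results I know of are these.

* Local mixing holds for abelian covers (Oh–Pan [OP], Pan [Pa]) and for certain Schottky groups in variable curvature (Vidotto [Vi]). Oh and Pan expected it for nilpotent covers. The recent general counting theorems of Edwards–Lee–Oh [ELO] take it as a hypothesis.
* For surfaces with ergodic geodesic flow there are time-averaged results (Aaronson–Sullivan [AS]).
* Boulanger [Bo] expressed $N(x,x,R)$ asymptotically through the heat kernel, when $n=2$ and the heat kernel has a polynomial lower bound. He obtained $N(R)\asymp e^{2R}R^{-3/2}$ for finitely generated geometrically infinite groups with $\Omega\ne\emptyset$ and injectivity radius bounded below.
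* The preprint [BM] studies the orbital function for general $\delta>n/2$ by spectral theory. Step 1 of §2, and its consequence $N(R+a)/N(R)\to e^{\delta a}$, are close to that work, and I do not claim them as new.

### 1.2 Orbits and mixing

Define a measure on $\bar X\times\bar X\times\mathbb R$ by
$$\mu_R=\frac1{N(R)}\sum_{\gamma\in\Gamma}\operatorname{Dirac}(\gamma o,\ \gamma^{-1}o,\ |\gamma|-R).$$

**Theorem A.** *Let $\delta>n/2$. Every sequence $R_k\to\infty$ has a subsequence along which $\mu_R$ converges vaguely to $\sigma\otimes\delta e^{\delta r}dr$, where $\sigma$ is a probability measure on $\Lambda\times\Lambda$ that is conformal in each variable. Along this subsequence,*
$$\frac{N(x,y,R+a)}{N(R)}\to e^{\delta a}k_\sigma(x,y),\qquad k_\sigma(x,y)=\int e^{-\delta b_\xi(x)-\delta b_\eta(y)}\,d\sigma(\xi,\eta).$$

We call such a $\sigma$ a *limit state*.

Call $\Gamma<\mathrm{PSL}_2(\mathbb C)$ *degenerate* if it is finitely generated, torsion-free and geometrically infinite, has no parabolics, and has $\Omega\neq\emptyset$. Then $\delta=2$ [BJ] and $\sum e^{-2|\gamma|}<\infty$. By tameness [Ag, CG, Ca], $\mathcal M=\Gamma\backslash\mathbb H^3$ consists of a compact set, flaring ends compactified by $\Gamma\backslash\Omega$, and finitely many degenerate ends of infinite volume.

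An end $\mathcal E$ has *bounded necks* if it contains compact sets $\Sigma_j$ of uniformly bounded diameter that leave every compact set and separate $\partial\mathcal E$ from infinity. Every degenerate end has this property when the injectivity radius is bounded below [Ca].

Let $a_t$ be the frame flow on $\Gamma\backslash G$, and let $M$ be the stabilizer of a unit tangent vector. Let $m^\pm$ be the Burger–Roblin measures of a conformal measure $\nu$, normalized as in §3.

**Theorem B.** *Let $\delta>n/2$, and assume one of the following.*

* *(a) $\Gamma$ is of divergence type.*
* *(b) $\Gamma$ is normal in a convex cocompact group $\Gamma_0$, with amenable quotient.*
* *(c) $\Gamma$ is degenerate with exactly one degenerate end, and this end has bounded necks.*

*Then the only limit state is $\nu\otimes\nu$, for a conformal probability measure $\nu$. For $M$-invariant $\psi_1,\psi_2\in C_c(\Gamma\backslash G)$,*
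$$\lim_{t\to\infty}\frac{e^{nt}}{N(t)}\int_{\Gamma\backslash G}\psi_1(x)\psi_2(xa_t)\,dx=\delta\, m^+(\psi_1)\,m^-(\psi_2).$$
*In case (a), if $\Gamma$ is Zariski dense, this holds for all $\psi_1,\psi_2\in C_c(\Gamma\backslash G)$.*

**Corollary.** *If the geodesic flow of a complete oriented hyperbolic manifold is ergodic for Liouville measure, then its frame flow is ratio mixing in the sense of Hopf and Krickeberg. That is,*
$$\frac{\operatorname{vol}(Aa_t\cap B)}{\operatorname{vol}(A'a_t\cap B')}\to\frac{\operatorname{vol}A\,\operatorname{vol}B}{\operatorname{vol}A'\,\operatorname{vol}B'}$$
*for all bounded Borel sets of positive volume with null boundary.*

Indeed, ergodicity is equivalent to $\sum e^{-n|\gamma|}=\infty$ (see [Ro]). Then $\nu$ is Lebesgue measure, $\Gamma$ is Zariski dense, and $m^\pm$ are Haar measures. By [Ca] and tameness, the corollary applies to every finitely generated Kleinian group with $\Lambda=S^2$.

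### 1.3 Circles

Let $n=2$ and $o=(0,1)$ in the upper half-space. Let $\hat C$ be the hyperbolic plane bounded by a circle $C$. A nonempty $\Gamma$-invariant family $\mathcal P$ of circles is of *finite type* if:

* it consists of finitely many orbits;
* each compact subset of $\mathbb H^3$ meets only finitely many of the planes $\hat C$;
* for $C\in\mathcal P$, every point of $C\cap\Lambda$ is conical or bounded parabolic.

The first two conditions are the standing assumptions of [OS]. The third is automatic for geometrically finite groups.

The third condition also holds when $\Gamma$ is degenerate and $\mathcal P$ bounds an invariant family of disjoint open discs. Those discs miss $\Lambda$, by minimality of $\Lambda$. A ray towards a point of $C\cap\Lambda$ therefore stays near the boundary of the convex hull of $\Lambda$, which is compact modulo $\Gamma$.

For a conformal measure $\nu$, put $\omega_\nu=(1+|z|^2)^\delta\nu$ on $\mathbb C$. Let $\operatorname{sk}_\nu(\mathcal P)$ be the skinning size of [OS] computed with $\nu$; see §4. For a limit state $\sigma$, put $\nu_\sigma(B)=\operatorname{sk}_{\sigma(B\times\,\cdot\,)}(\mathcal P)$.

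**Theorem C.** *Let $\delta>1$ and let $\mathcal P$ be of finite type. Then each $\nu_\sigma$ is a finite nonzero conformal measure. If $\sigma$ is the limit state along $R=\log T_k$, then*
$$N_{T_k}(\mathcal P,E)/N(\log T_k)\to\omega_{\nu_\sigma}(E)$$
*for every bounded Borel set $E$ whose boundary is null for the limit measure.*

*Hence $N_T(\mathcal P,E)\asymp N(\log T)$ for every bounded open $E$ meeting $\Lambda$. In each case of Theorem B, for bounded $E$ with $\nu(\partial E)=0$,*
$$\lim_{T\to\infty}\frac{N_T(\mathcal P,E)}{N(\log T)}=\operatorname{sk}_\nu(\mathcal P)\,\omega_\nu(E).$$

For geometrically finite groups, $N(R)\sim e^{\delta R}/(\delta|m^{\rm BMS}|)$, and this is the Oh–Shah formula. Circles through parabolic points that are not bounded are not covered.

Let $\mathcal N$ be a closed hyperbolic 3-manifold fibring over the circle with connected fibre. An end is *asymptotically periodic with model $\mathcal N$* if, for each $\varepsilon>0$, some neighbourhood of it is $(1+\varepsilon)$-bi-Lipschitz diffeomorphic to a neighbourhood of an end of the infinite cyclic cover of $\mathcal N$. For such an end put
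$$\kappa=\sqrt{\operatorname{vol}\mathcal N}\;\|\alpha\|_{L^2(\mathcal N)},$$
where $\alpha$ is the harmonic 1-form in the integral class of the fibration.

**Theorem D.** *(1) Let $\Gamma$ be degenerate, with all degenerate ends $\mathcal E_1,\dots,\mathcal E_p$ asymptotically periodic. Let $h_i(x)=\int e^{-2b_\xi(x)}d\nu_i(\xi)$ be the limit of the Green function $G_0(x,y)$ of $\mathcal M$ as $y\to\infty$ in $\mathcal E_i$. Then*
$$N(x,y,R)\sim\sqrt{\frac\pi2}\,\sum_i\kappa_i\,h_i(x)h_i(y)\,\frac{e^{2R}}{R^{3/2}}.$$
*For $\mathcal P$ of finite type and bounded $E$ with all $\nu_i(\partial E)=0$,*
$$\lim_{T\to\infty}\frac{(\log T)^{3/2}}{T^2}N_T(\mathcal P,E)=\sqrt{\frac\pi2}\,\sum_i\kappa_i\operatorname{sk}_{\nu_i}(\mathcal P)\,\omega_{\nu_i}(E).$$

*(2) There is a degenerate group with two degenerate ends, for which $\Omega$ is a single orbit of disjoint round discs, with the following property. If $\mathcal P$ is the family of their boundary circles, then $N_T(\mathcal P,E_1)/N_T(\mathcal P,E_2)$ has no limit for some open discs $E_1,E_2$ meeting $\Lambda$.*

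**Theorem E.** *For every $\delta\in(0,1]$ there are a Kleinian group of divergence type with exponent $\delta$, a family $\mathcal P$ of finite type bounding disjoint discs, and bounded open sets $E_0,E_1$ whose boundaries miss $\Lambda$, such that $N(R+1)/N(R)$ is unbounded and*
$$\liminf_{T\to\infty}\frac{N_T(\mathcal P,E_0)}{N_T(\mathcal P,E_1)}=0,\qquad \limsup_{T\to\infty}\frac{N_T(\mathcal P,E_0)}{N_T(\mathcal P,E_1)}=\infty.$$

The proofs reverse the usual order and deduce mixing from counting. Positivity of spectral measures is used as in the strong ratio limit theorems for reversible Markov chains and heat kernels (Orey [Or], Davies [Da]). The idea of two competing ends in Theorem D(2) comes from Kozma's counterexample for graphs [Ko].

## 2. Proof of Theorem A

Fix $s_0\in(n/2,\delta)$.

**Step 1: spectral concentration.** Let $f,g\in C_c(X)$ be real. Let $\varphi$ be a bounded Borel function on $\mathbb R$ that vanishes near $+\infty$. Put
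$$I_R(f,g;\varphi)=\sum_\gamma\iint f(x)g(y)\,\varphi(d(x,\gamma y)-R)\,dx\,dy,\qquad \tilde\varphi(s)=\int\varphi(r)e^{sr}dr.$$
We omit $\varphi$ from the notation when $\varphi=1_{(-\infty,0]}$.

Write the spectrum of the Laplacian $\Delta\ge0$ on $L^2(\Gamma\backslash X)$ as $s(n-s)$, with $s\in[n/2,n]\cup(n/2+i\mathbb R_+)$. Let $m_{f,g}$ be the spectral measure of the periodizations of $f$ and $g$. By the Selberg transform,
$$I_R(f,g;\varphi)=\int H_R\,dm_{f,g},\qquad H_R(s)=|S^n|\int_0^\infty\varphi(r-R)\Phi_s(r)\sinh^n r\,dr.$$
Here $\Phi_s(r)=\int_{S^n}(\cosh r-\theta_1\sinh r)^{s-n}d\theta$ is the spherical function, and $d\theta$ is normalized.

For $s\in[s_0,n]$, the quantity $e^{(n-s)r}\Phi_s(r)$ increases with $r$ to $\int((1-\theta_1)/2)^{s-n}d\theta$. This limit is finite and continuous in $s$ because $s>n/2$. By Dini's theorem the convergence is uniform. Hence
$$H_R(s)=e^{sR}\big(c(s)\tilde\varphi(s)+o(1)\big)\quad\text{uniformly on }[s_0,n],$$
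with $c$ positive and continuous. For $n=2$ we have $c(2)=\pi$. On the rest of the spectrum, $|\Phi_s|\le\Phi_{s_0}$, so $H_R(s)=O(e^{s_0R})$.

Put $L_{f,g}(R)=\int_{[s_0,n]}e^{sR}dm_{f,g}$. If $f\ge0$ is nonzero and supported in $B(o,\rho)$, then
$$N(R-2\rho)\le\Big(\int f\Big)^{-2}I_R(f,f)\le N(R+2\rho).$$
Since $m_{f,f}$ is a positive measure, comparing exponential growth rates shows that the largest real point of its support is $\delta$.

It follows that $L_{f,f}(R)=e^{(\delta+o(1))R}$. The probability measures $e^{sR}dm_{f,f}/L_{f,f}(R)$ on $[s_0,n]$ therefore concentrate at $\delta$. Also $e^{s_0a}\le L_{f,f}(R+a)/L_{f,f}(R)\le e^{na}$ for $a\ge0$. Thus $L_{f,f}\asymp N$ on $[0,\infty)$, and
$$N(R+a)\le Ce^{na}N(R),\qquad N(R-a)\le Ce^{-s_0a}N(R)\qquad(R,a\ge0).\tag{1}$$

For general $f,g$, split into positive and negative parts and use $2|m_{f,g}|\le m_{f,f}+m_{g,g}$. We get
$$I_R(f,g;\varphi)=c(\delta)\,\tilde\varphi(\delta)\,L_{f,g}(R)+o(N(R)).\tag{2}$$

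**Step 2: limits.** By (1), the measures $\mu_R$ are vaguely precompact and lose no mass at $r=-\infty$. Let $\mu$ be a limit. It is carried by $\Lambda\times\Lambda\times\mathbb R$.

Uniformly for $x,y$ in compact sets, as $|\gamma|\to\infty$,
$$d(x,\gamma y)=|\gamma|+b_{\gamma y}(x)+b_{\gamma^{-1}o}(y)=|\gamma|+b_{\gamma o}(x)+b_{\gamma^{-1}o}(y)+o(1).\tag{3}$$
Let $\varphi\in C_c(\mathbb R)$ satisfy $\tilde\varphi(\delta)=0$. Divide (2) by $N(R)$ and pass to the limit. Since $f$ and $g$ are arbitrary,
$$\int\varphi\big(r+b_\xi(x)+b_\eta(y)\big)\,d\mu(\xi,\eta,r)=0\quad\text{for all }x,y\in X.\tag{4}$$
With $x=y=o$, this shows that the $r$-marginal of $\mu$ is a multiple of $e^{\delta r}dr$. Since $\mu_R(r\le0)=1$, the marginal is $\delta e^{\delta r}dr$.

**Step 3: the limit is a product.** Put $\mu'=e^{-\delta r}\mu$. By (4), for every $\psi\in C_c(\mathbb R)$ with $\int\psi=0$,
$$\int\psi\big(r+b_\xi(x)+b_\eta(y)\big)\,e^{-\delta b_\xi(x)-\delta b_\eta(y)}\,d\mu'=0.\tag{5}$$

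Let $x_\theta$ be the point at distance $\rho$ from $o$ in direction $\theta$. Then $e^{b_\xi(x_\theta)}=\cosh\rho-\langle\theta,\xi\rangle\sinh\rho$. If $Y$ is a spherical harmonic of degree $l$, the Funk–Hecke formula gives
$$\int Y(\theta)\,F(b_\xi(x_\theta))\,e^{-\delta b_\xi(x_\theta)}d\theta=Y(\xi)\int F\,d\beta_{l,\rho}\qquad(F\in C(\mathbb R)).$$
Here $\beta_{l,\rho}$ is a signed measure on $[-\rho,\rho]$ with Fourier transform
$$\hat\beta_{l,\rho}(\tau)=\int(\cosh\rho-\theta_1\sinh\rho)^{-z}P_l(\theta_1)\,d\theta,\qquad z=\delta+i\tau,$$
and $P_l$ is the zonal polynomial of degree $l$.

The polynomial $P_l$ is orthogonal to all polynomials of lower degree. The binomial series therefore gives
$$\hat\beta_{l,\rho}(\tau)=c_l\,z(z+1)\cdots(z+l-1)\,\rho^l+O(\rho^{l+1}),\qquad c_l>0.$$
So for each real $\tau$, we have $\hat\beta_{l,\rho}(\tau)\ne0$ for all small $\rho>0$.

Let $Y,Y'$ be harmonics of degrees $l,l'$. By Step 2, the $r$-marginal of $Y(\xi)Y'(\eta)\mu'$ is $w(r)dr$ with $w$ bounded. Take $x=x_\theta$ and $y=x_{\theta'}$ in (5), and integrate against $Y(\theta)Y'(\theta')$. We find that $w*\beta_{l,\rho}*\beta_{l',\rho}$ annihilates every $\psi$ of integral zero, so it is constant.

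Hence the distribution $\hat\beta_{l,\rho}\hat\beta_{l',\rho}\hat w$ is supported at $0$ for every $\rho$. By the non-vanishing above, $\hat w$ is supported at $0$. So $w$ is a polynomial, and being bounded, it is constant. The products $Y(\xi)Y'(\eta)$ span a dense subspace of $C(S^n\times S^n)$. Therefore $\mu=\sigma\otimes\delta e^{\delta r}dr$ for a probability measure $\sigma$.

**Step 4: conformality.** Fix $g\in\Gamma$ and substitute $g\gamma$ for $\gamma$ in $\mu_R$. By (3), $\mu$ is invariant under
$$(\xi,\eta,r)\mapsto(g\xi,\ \eta,\ r+b_\xi(g^{-1}o)).$$
For $\mu=\sigma\otimes\delta e^{\delta r}dr$, this says exactly that $\sigma$ is conformal in the first variable. The second variable is symmetric. The formula for $N(x,y,R+a)$ follows from (3). ∎

Since $L_{f,f}\ge0$, formula (2) also shows that every $k_\sigma$ is a positive semidefinite kernel.

## 3. Proof of Theorem B

### 3.1 Uniqueness of the limit state

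Suppose $\Lambda$ carries only one conformal probability measure $\nu$. Then each $\sigma(\,\cdot\times B)$ is a multiple of $\nu$, and $\sigma(\Lambda\times\cdot\,)=\nu$. So $\sigma=\nu\otimes\nu$.

**Case (a).** Uniqueness of $\nu$ is classical [Ro, Corollary 1.8].

**Case (c).** We follow Sullivan's argument [Su2]. A conformal measure on $\Lambda$ is determined by its Poisson transform $h(x)=\int e^{-2b_\xi(x)}d\nu$. This is a positive harmonic function on $\mathcal M$ that tends to $0$ in the flaring ends.

Let $h,h'$ be two such functions. By Harnack's inequality, $h'/h$ varies by a bounded factor on each neck $\Sigma_j$. By the maximum principle, it varies by at most the same factor on the region cut off by $\Sigma_j$, and hence on $\mathcal M$. So $c=\inf h'/h>0$. If $h'-ch$ were nonzero, the same argument would give $\inf(h'-ch)/h>0$, which is false. Thus $h'=ch$.

**Case (b).** The groups $\Gamma$ and $\Gamma_0$ have the same limit set, and they have the same exponent by [Ro2]. Let $\nu$ be the Patterson–Sullivan probability measure of $\Gamma_0$. Then $\nu(B(\xi,\varepsilon))\asymp\varepsilon^\delta$ for $\xi\in\Lambda$, and $\Gamma_0$ is ergodic for $\nu\otimes\nu$ [Su].

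By normality, $k_\sigma(gx,gy)=k_\sigma(x,y)$ for $g\in\Gamma_0$. Positive semidefiniteness then gives $k_\sigma(x,y)\le k_\sigma(o,o)=1$ for $x,y\in\Gamma_0o$.

For each $\xi\in\Lambda$ and $\varepsilon<1$, convex cocompactness provides $x\in\Gamma_0o$ with $e^{-b_\zeta(x)}\ge c/\varepsilon$ for all $\zeta\in B(\xi,\varepsilon)$. Hence $\sigma(B(\xi,\varepsilon)\times B(\eta,\varepsilon))\le C\varepsilon^{2\delta}$, and so $\sigma\ll\nu\otimes\nu$.

Substituting $g\gamma g^{-1}$ for $\gamma$, as in Step 4, shows that $\sigma$ transforms under the diagonal action of $\Gamma_0$ exactly as $\nu\otimes\nu$ does. Its density is therefore invariant, hence constant.

### 3.2 Mixing

Let $K$ be the stabilizer of $o$, and let $\xi^\pm=\lim_{t\to\pm\infty}a_to$. Let $U=\{u:a_{-t}ua_t\to e\text{ as }t\to+\infty\}$, and let $\bar U$ be the opposite horospherical group. Normalize Haar measure by $dg=d\tau\,dm\,du\,d\bar u$ for $g=a_\tau mu\bar u$, with $dm$ a probability measure.

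Let $\nu^\pm$ be the $M$-invariant lifts of $\nu$ to $K$ under $k\mapsto k\xi^\pm$. The measures $m^\pm$ are induced by the $\Gamma$-invariant measures
$$\int F(ka_\tau u)\,e^{\delta\tau}du\,d\tau\,d\nu^+(k),\qquad \int F(ka_\tau\bar u)\,e^{-\delta\tau}d\bar u\,d\tau\,d\nu^-(k).$$

Write $\psi_i$ as the periodization of $F_i\in C_c(G)$. The correlation equals $\sum_\gamma J_t(\gamma)$, where
$$J_t(\gamma)=\int F_1(g)F_2(\gamma^{-1}ga_t)\,dg.$$
Write $\gamma=k_1a_{t+r}k_2^{-1}$ with $t+r=|\gamma|$. Only bounded $r$ contribute. Substitute $g=k_1h$ with $h=a_\tau mu\,(a_t\bar ua_{-t})$. This gives
$$e^{nt}J_t(\gamma)=\int F_1(k_1a_\tau mu\,a_t\bar ua_{-t})\,F_2(k_2a_{\tau-r}m\,a_{-t}ua_t\,\bar u)\,d\tau\,dm\,du\,d\bar u.$$

For large $t$ the integrand has uniformly bounded support. Indeed, on its support both $h$ and $h'=a_{-t}ha_t$ are bounded. From $h'^{-1}a_{-t}o=a_{-t}h^{-1}o$ we get $h'^{-1}\xi^-\to\xi^-$. So $h'^{-1}\xi^+=\bar u^{-1}\xi^+$ stays away from $\xi^-$. This bounds $\bar u$, and then $\tau$ and $u$.

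Consequently $e^{nt}J_t(\gamma)=J(k_1,k_2,r)+o(1)$ uniformly, where
$$J(k_1,k_2,r)=\int F_1(k_1a_\tau mu)\,F_2(k_2a_{\tau-r}m\bar u)\,d\tau\,dm\,du\,d\bar u.$$
If at least one $F_i$ is $M$-invariant, then $J$ is a compactly supported continuous function of $(k_1\xi^+,k_2\xi^-,r)$. The points $k_1\xi^+$ and $k_2\xi^-$ are asymptotic to $\gamma o$ and $\gamma^{-1}o$. By Theorem A, the normalized correlation converges to
$$\int J\,d\nu^+d\nu^-\,\delta e^{\delta r}dr=\delta\,m^+(\psi_1)m^-(\psi_2).$$

**The frame flow.** Now let $\Gamma$ be Zariski dense and of divergence type. We use [LLLO, Proposition 1.4]: *for Zariski dense $\Gamma$, every $U$-invariant ergodic Radon measure carried by the points whose forward $a_t$-orbit returns to a compact set at arbitrarily large times is quasi-invariant under $M$ and $\{a_t\}$.*

This implies that $m^+$ is $U$-ergodic. The measure $\nu$ is carried by conical points [Ro], so the proposition applies to almost every ergodic component of $m^+$. By ergodicity, such a component is $M$-invariant and is scaled by $a_t$. It is therefore the Burger–Roblin measure of a conformal density, of some dimension, carried by conical points. By the shadow lemma that dimension is $\delta$. So the component is a multiple of $m^+$.

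Fix $\psi_2\ge0$ and regard the normalized correlation as a measure in $\psi_1$. Majorizing $\psi_2$ by an $M$-invariant function shows that these measures are precompact and that each limit is at most $Cm^+$.

Each limit is also $U$-invariant. Translating $\psi_1$ by $u$ amounts to translating $\psi_2$ by $a_{-t}u^{-1}a_t\to e$, and this changes $\psi_2$ by at most $o(1)$ times a fixed $M$-invariant function in $C_c$. By ergodicity, each limit is a multiple of $m^+$. Testing on an $M$-invariant $\psi_1$ shows that the multiple is $\delta m^-(\psi_2)$. ∎

## 4. Proof of Theorem C

By additivity we may assume $\mathcal P=\Gamma C$. Let $\Gamma_C$ be the stabilizer of $C$. Let $\pi:\bar X\to\hat C\cup C$ be the nearest-point projection, which is continuous.

Fix $y_0\in\hat C$. On $\hat C$ put
$$\chi_0(y)=\max\{0,\ 1-d(y,y_0)+d(y,\Gamma_Cy_0)\},\qquad\chi=\chi_0\Big/\sum_{h\in\Gamma_C}\chi_0\circ h.$$
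Extend $\chi$ to $\bar X\setminus C$ by $\chi=\chi\circ\pi$. Then $\chi$ is continuous and $\sum_{h\in\Gamma_C}\chi\circ h=1$. So for any function $\Theta\ge0$ on circles,
$$\sum_{C'\in\mathcal P}\Theta(C')=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}o)\,\Theta(\gamma C).\tag{6}$$

The function $u(z)=-b_z(\pi z)$ is continuous on $\bar X\setminus C$, and $u(z)=d(z,o)-d(z,\hat C)$ for $z\in X$. The forward endpoint map identifies the unit normal bundle of $\hat C$ with $S^2\setminus C$. In these terms the definition in [OS] reads
$$\operatorname{sk}_\nu(\mathcal P)=\int_{S^2\setminus C}\chi\,e^{\delta u}d\nu.$$

**Lemma 4.1.** *For each $\varepsilon>0$ there is a neighbourhood $\mathcal V$ of $C$ in $\bar X$ such that, for all $R\ge0$,*
$$\sum_{\gamma:\ \gamma o\in\mathcal V,\ d(\gamma o,\hat C)\le R}\chi(\gamma o)\le\varepsilon N(R).$$

*Proof.* Let $Z=\{z\in\Gamma o:\chi(z)>0\}$ and $S=\bar Z\cap C\subset\Lambda$. Take $p\in S$. By the definition of $\chi_0$,
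$$b_p(hy_0)\ge b_p(y_0)-1\quad\text{for all }h\in\Gamma_C.$$

Suppose $p$ is conical. Then some sequence $\gamma_ko$ tends to $p$ within bounded distance of the ray $[y_0,p)\subset\hat C$. The planes $\gamma_k^{-1}\hat C$ all meet a fixed compact set, so after passing to a subsequence they coincide. Then $h_k=\gamma_k\gamma_1^{-1}$ lies in $\Gamma_C$ and $b_p(h_ky_0)\to-\infty$, a contradiction. So $p$ is bounded parabolic.

Choose coordinates with $p=\infty$, so that $C$ is a line. Let $V$ be the group of translations in $\Gamma$, and put $V_C=V\cap\Gamma_C$. The orbit $\Gamma o$ has bounded height and lies within bounded distance of the convex hull of $\Lambda$. Since $p$ is bounded parabolic, $\Gamma o\subset B+V$ for some set $B$ that is bounded in the Euclidean metric.

By local finiteness, projection orthogonal to $C$ embeds $V/V_C$ as a discrete subgroup of $\mathbb R$. Index the cosets accordingly as $v_j+V_C$, with $j\in\mathbb Z$ or only $j=0$. Put $Z_j=Z\cap(B+v_j+V_C)$.

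Each $Z_j$ is bounded in the Euclidean metric. Indeed, for $z\in B+v_j+t$ with $t\in V_C$, the difference $d(\pi z,y_0)-d(\pi z,y_0+t)$ tends to infinity uniformly as $|t|\to\infty$. So $\chi(z)=0$ for large $|t|$.

For large $|j|$, the set $Z_j$ lies at horizontal distance at least $c|j|$ from $C$. Hence $S\setminus\{p\}$ is bounded, so $p$ is isolated in $S$. Since $S$ is compact, it is finite.

We have $\sinh d((w,h),\hat C)=\operatorname{dist}(w,C)/h$. So for large $|j|$, a point of $Z_j$ within distance $R$ of $\hat C$ has height at least $c|j|e^{-R}$. Since $\sum_{t\in V_C}\chi(z+t)\le1$, the contribution of $Z_j$ to the sum is at most the number of $\gamma$ with $\gamma o\in B$ of height at least $c|j|e^{-R}$. By (1), this is at most
$$N(R-\log|j|+c')\le C|j|^{-s_0}N(R).$$

Since $s_0>1$, the contribution of $|j|>J$ is at most $\varepsilon N(R)/\#S$ for large $J$. Choose a neighbourhood of $p$ that misses $Z_j$ for $|j|\le J$. Let $\mathcal V$ be the union of $\bar X\setminus\bar Z$ and these neighbourhoods, over $p\in S$. ∎

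Return to the original coordinates. A circle $C'$ with centre $z$ and radius $\rho$ satisfies
$$\sinh d(o,\hat C')=\big|1+|z|^2-\rho^2\big|/2\rho.$$
Suppose $|\gamma|\to\infty$, with $\gamma o\to\xi\in\mathbb C$ and $\gamma^{-1}o\to\eta\notin C$. Then $\gamma C$ shrinks to $\xi$, and
$$\log\operatorname{curv}(\gamma C)=|\gamma|-u(\eta)-\log(1+|\xi|^2)+o(1).\tag{7}$$

Let $0\le\psi\in C_c(\mathbb C)$. Apply (6) with $\Theta(C')$ equal to the value of $\psi$ at the centre of $C'$ if $1\le\operatorname{curv}C'<T_k$, and to $0$ otherwise. Every nonzero term has $d(\gamma^{-1}o,\hat C)\le\log T_k+O(1)$.

Insert a cutoff $\vartheta(\gamma^{-1}o)$, where $\vartheta\in C_c(\bar X\setminus C)$ and $0\le\vartheta\le1$. By (7) and Theorem A, the resulting sum divided by $N(\log T_k)$ tends to
$$\int\psi(\xi)(1+|\xi|^2)^\delta\,\vartheta(\eta)\chi(\eta)e^{\delta u(\eta)}\,d\sigma(\xi,\eta).$$
By Lemma 4.1 and (1), the cutoff changes the normalized sum by an amount that tends to $0$ uniformly in $k$ as the sets $\{\vartheta=1\}$ exhaust $\bar X\setminus C$. So without the cutoff the limit is $\omega_{\nu_\sigma}(\psi)$.

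The same computation applies with $\Theta$ the indicator of $d(o,\hat C')\le R$. The sum (6) is then $O(N(R))$ by Lemma 4.1, which shows that $\nu_\sigma$ is finite. It is conformal because $\sigma$ is conformal in the first variable.

It is also nonzero. The second marginal of $\sigma$ has support $\Lambda$, and $\Lambda\not\subset C$ because $\delta>1$. So the skinning size of that marginal is positive.

For each $\rho>0$, only finitely many circles meeting a bounded set have radius greater than $\rho$. The statement for $E$ therefore follows by approximating $1_E$. Finally, every $\nu_\sigma$ has support $\Lambda$, and this gives the two-sided bound by passing to subsequences. ∎

## 5. Proof of Theorem D

### 5.1 The resolvent near zero

Let $\Gamma$ be degenerate, and assume that all its degenerate ends $\mathcal E_i$ have bounded necks. Asymptotically periodic ends do. Put $G_\lambda=(\Delta+\lambda)^{-1}$ on $\mathcal M$. For $\lambda\ge0$ its kernel is
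$$G_\lambda(x,y)=\sum_\gamma\frac{e^{-\sqrt{1+\lambda}\;d(x,\gamma y)}}{4\pi\sinh d(x,\gamma y)}.$$
For $y$ in a compact subset of $X\cup\Omega$ and bounded $x$, we have $d(y,\gamma x)\ge d(o,y)+|\gamma|-C$. So $G_0(x,y)=O(e^{-2d(o,y)})$ far out in the flaring ends, and it is square integrable there.

The ends $\mathcal E_i$ are parabolic. A cutoff across the unit neighbourhood of a neck has bounded energy. Averaging many of them gives compactly supported functions $\phi_j\to1$ on $\mathcal E_i$, equal to $1$ on $\partial\mathcal E_i$, with $\int|\nabla\phi_j|^2\to0$. In particular, bounded harmonic functions obey the maximum and minimum principles in $\mathcal E_i$.

**Lemma 5.1.** *The limit $h_i(x)=\lim_{y\to\infty,\,y\in\mathcal E_i}G_0(x,y)$ exists and is a positive harmonic function. For $i\ne j$, the functions $h_i$ and $h_j$ are not proportional.*

*Proof.* Let $v=G_0(x,\cdot)$, and let $a$ be its lower limit in $\mathcal E_i$. The minimum principle gives $0<\min_{\Sigma_k}v\le a$ for large $k$. Harnack's inequality for $v-a+\varepsilon$ then gives $\max_{\Sigma_k}v\le a+C\varepsilon$ for large $k$. By the maximum principle, $v\to a$. By Harnack's inequality the convergence is locally uniform in $x$, so $h_i$ is harmonic.

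Fix $x_i$ in the interior of $\mathcal E_i$. Comparing Green functions on $\partial\mathcal E_i$ gives $h_i\le CG_0(\cdot,x_i)$ outside $\mathcal E_i$. If $h_i$ and $h_j$ were proportional, then $h_i$ would be bounded on $\mathcal M$ and would tend to $0$ in the flaring ends. Parabolicity would force $h_i=0$. ∎

Let $\mathcal W\subset\mathcal M$ be a closed, connected, noncompact region with compact smooth boundary that contains no flaring end. Put
$$q_{\mathcal W}(\lambda)=\min\Big\{\int_{\mathcal W}|\nabla v|^2+\lambda v^2\ :\ v=1\text{ on }\partial\mathcal W\Big\},$$
and let $v^{\mathcal W}_\lambda$ be the minimizer. Testing its equation against $\phi_j-v_\lambda^{\mathcal W}$ and letting $j\to\infty$ gives
$$q_{\mathcal W}(\lambda)=\lambda\int_{\mathcal W}v_\lambda^{\mathcal W}.$$
By parabolicity, $v_\lambda^{\mathcal W}\uparrow1$ locally uniformly as $\lambda\downarrow0$. Since the volume is infinite, $q_{\mathcal W}(\lambda)/\lambda\to\infty$.

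On a neighbourhood $\mathcal E'\subset\mathcal W$ of an end, the maximum principle gives
$$\big(\min\nolimits_{\partial\mathcal E'}v_\lambda^{\mathcal W}\big)\,v_\lambda^{\mathcal E'}\le v_\lambda^{\mathcal W}\le v_\lambda^{\mathcal E'}.$$
Therefore, up to a factor $1+o(1)$ as $\lambda\to0$, the function $q_i=q_{\mathcal E_i}$ does not depend on the chosen neighbourhood of the end. Moreover $q_{\mathcal W}\sim\sum q_i$, summed over the ends of $\mathcal W$.

**Lemma 5.2.** *For nonzero $f,g\ge0$ in $C_c(\mathcal M)$, as $\lambda\to0$,*
$$\langle(G_0-G_\lambda)f,g\rangle\sim\sum_iq_i(\lambda)\langle f,h_i\rangle\langle g,h_i\rangle.$$

*Proof.* By the resolvent identity, the left side equals $\lambda\int(G_\lambda f)(G_0g)$. Choose neighbourhoods $\mathcal E_i'$ of the ends, disjoint from $\operatorname{supp}f$, on which $G_0f$ and $G_0g$ are within $\varepsilon$ of $\langle f,h_i\rangle$ and $\langle g,h_i\rangle$. The complement of these neighbourhoods contributes $O(\lambda)$.

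For small $\lambda$, the function $G_\lambda f$ is within $2\varepsilon$ of $\langle f,h_i\rangle$ on $\partial\mathcal E_i'$. So on $\mathcal E_i'$ it lies between $(\langle f,h_i\rangle\pm2\varepsilon)v_\lambda^{\mathcal E_i'}$. Integrate, and let $\varepsilon\to0$. ∎

**Lemma 5.3.** *An asymptotically periodic end satisfies $q(\lambda)\sim\kappa\sqrt\lambda$.*

*Proof.* A $(1+\varepsilon)$-bi-Lipschitz map changes $q$ by a factor $1+O(\varepsilon)$. So we may work on an end $\mathcal E$ of the cyclic cover of $\mathcal N$. There $\alpha=dH$, and we choose the sign so that $H\to+\infty$.

Put $m=\|\alpha\|^2/\operatorname{vol}\mathcal N$, and solve $\Delta w=|\alpha|^2-m$ on $\mathcal N$. For small $\tau>0$, the function $v=e^{-\tau H+\tau^2w}$ satisfies
$$\Delta v=-(m\tau^2+O(\tau^3))\,v,\qquad v|_{\partial\mathcal E}=1+O(\tau),\qquad\int_{\mathcal E}v\sim\frac{\operatorname{vol}\mathcal N}\tau.$$
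Take $\tau=(1\mp\varepsilon)\sqrt{\lambda/m}$. For small $\lambda$, the function $v$ is then a supersolution, respectively a subsolution, of $\Delta+\lambda$. Comparison gives
$$q(\lambda)=\lambda\int v_\lambda^{\mathcal E}\sim\operatorname{vol}\mathcal N\,\sqrt{m\lambda}=\kappa\sqrt\lambda.\qquad∎$$

### 5.2 Proof of part (1)

Let $0\le f\in C_c(X)$ be nonzero, and identify it with its periodization. Put $B=\sum\kappa_i\langle f,h_i\rangle^2$. Regard $m_{f,f}$ as a measure in the eigenvalue $t=s(2-s)$. Lemmas 5.2 and 5.3 say that
$$\int\frac1{t+\lambda}\,\frac{dm_{f,f}(t)}t\sim B\lambda^{-1/2}\qquad(\lambda\to0).$$

Karamata's Tauberian theorem for Stieltjes transforms [BGT, §1.7] gives $\int_0^xt^{-1}dm_{f,f}\sim\frac{2B}\pi x^{1/2}$ as $x\to0$. Hence $m_{f,f}[0,x]\sim\frac{2B}{3\pi}x^{3/2}$. Since $2-s\sim t/2$, it follows that
$$L_{f,f}(R)\sim\sqrt{2/\pi}\;B\,e^{2R}R^{-3/2}.$$
In (2) we have $c(2)\tilde\varphi(2)=\pi/2$, so $I_R(f,f)\sim\sqrt{\pi/2}\,B\,e^{2R}R^{-3/2}$.

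Along a sequence with limit state $\sigma$, we also have $I_R(f,f)/N(R)\to\iint f(x)f(y)k_\sigma(x,y)$. So along that sequence $e^{2R}R^{-3/2}/N(R)$ tends to some $c>0$. By polarization,
$$k_\sigma(x,y)=c\sqrt{\pi/2}\,\sum_i\kappa_ih_i(x)h_i(y).$$
The condition $k_\sigma(o,o)=1$ determines $c$. Injectivity of the Poisson transform gives $\sigma=c\sqrt{\pi/2}\sum\kappa_i\,\nu_i\otimes\nu_i$. Both formulas now follow from Theorems A and C. ∎

### 5.3 Proof of part (2)

**Two models with the same fibre.** Take a closed fibred hyperbolic 3-manifold $\mathcal N$ with $b_1\ge2$. The Thurston norm is an integral linear form on an open cone of fibred classes [Th2]. Choose integral coordinates in which this form is a positive multiple of the first coordinate.

For a large prime $p$, the cone contains four integer points $(p,m+i,z)$ with $0\le i\le3$. At least three of them are primitive. The squared $L^2$ norm of the harmonic representative is strictly convex along this line, so it takes each value at most twice. We obtain two pseudo-Anosov maps of the same closed surface $S$ whose constants $\kappa'$ and $\kappa''$ differ.

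**A family of groups.** By [My] there is a compact orientable irreducible, atoroidal, acylindrical 3-manifold $W$ whose incompressible boundary consists of three copies $S_0,S_1,S_2$ of $S$. Let $DW$ be its double along $S_0$. We use the following standard facts.

1. Every assignment of ending laminations to the boundary components of $DW$ is realized by a hyperbolic structure without cusps [Ohs]. This structure is unique [BCM].
2. The structure depends continuously on the laminations, in the sense of smooth convergence on compact sets. Indeed, algebraic limits exist by [Th1]. They have the limiting ending laminations by [Br], hence no cusps, and the convergence is then strong by [AC].
3. An end whose lamination is fixed by a pseudo-Anosov map is asymptotically periodic, with the mapping torus as its model ([Mc, Chapter 3], together with [BCM]).
4. The space $\mathcal{EL}(S)$ of ending laminations is completely metrizable, and every mapping class group orbit in it is dense.

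Put a fixed pseudo-Anosov lamination on $S_2$, with constant $\kappa_2$. Put a variable lamination $\ell$ on $S_1$, and put the mirror images on the other half of $DW$. By uniqueness, the reflection of $DW$ is realized by an isometry, so $S_0$ is totally geodesic.

The subgroup $\Gamma_\ell=\pi_1W$ is degenerate. Its convex core $\mathcal W_\ell$ has geodesic boundary $S_0$ and two degenerate ends. So its ordinary set is a single orbit of disjoint round discs.

For fixed $\lambda>0$, the number $q_{\mathcal W_\ell}(\lambda)$ is continuous in $\ell$. To see this, restrict the variational problem to the $L$-neighbourhood of $S_0$. Free and zero outer boundary conditions give a lower and an upper bound. Multiplying by a cutoff of slope $1/L$ shows that these bounds differ by a factor of at most $(1+1/(L\sqrt\lambda))^2$. Now apply fact 2.

Fix $D$ larger than the diameter of a fibre in the cyclic cover of the first model. For $j\ge1$ and $\kappa\in\{\kappa',\kappa''\}$, consider these conditions on $\ell$:

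* $|q_{\mathcal W_\ell}(\lambda)/\sqrt\lambda-\kappa_2-\kappa|<1/j$ for some $\lambda\in(0,1/j)$;
* the end $\mathcal E_1$ contains a surface parallel to $S_1$, of diameter less than $D$, at distance more than $j$ from $S_0$.

Each condition is open. By facts 3 and 4 and Lemma 5.3, each is dense. By Baire's theorem some $\ell$ satisfies all of them.

Let $\Gamma=\Gamma_\ell$. Both of its degenerate ends have bounded necks. We have $q_2\sim\kappa_2\sqrt\lambda$, while $q_1/\sqrt\lambda$ accumulates at both $\kappa'$ and $\kappa''$. Thus
$$q_1(\lambda)/q_2(\lambda)\ \text{ has no limit in }[0,\infty]\text{ as }\lambda\to0.\tag{8}$$

**The circles do not equidistribute.** Let $\hat C$ be a lift of $S_0$, and use the notation of §4. Every point of $C$ is conical and $\sum e^{-2|\gamma|}<\infty$. So every conformal measure $\nu$ has $\nu(C)=0$, by the shadow lemma.

For $y\in\hat C$ and $\eta\notin C$ we have $e^{-b_\eta(y)}=e^{u(\eta)}/\cosh d(y,\pi\eta)$. Also $\int_{\hat C}\cosh^{-2}d(y,y')\,dy=2\pi$ for $y'\in\hat C$. The measure $e^{-2b_\eta(y)}d\nu(\eta)\,dy$ is invariant under the diagonal action of $\Gamma_C$. We may therefore exchange the weight $\chi(y)$ for $\chi(\eta)$, and we get
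$$\int_{S_0}\int e^{-2b_\eta(y)}d\nu(\eta)\,dy=2\pi\operatorname{sk}_\nu(\mathcal P).$$

Let $0\le g\in C_c(\mathcal M)$ be the convolution of the area measure of $S_0$ with a radial bump function of integral one. Since $k_\sigma(x,\cdot)$ is harmonic,
$$\int k_\sigma(x,y)g(y)\,dy=\int_{S_0}k_\sigma(x,y)\,dy=2\pi\int e^{-2b_\xi(x)}d\nu_\sigma(\xi).$$

Suppose that all the measures $\nu_\sigma$ are proportional. Then, by Theorem A, $I_R(f,g)/I_R(f',g)$ converges as $R\to\infty$ for all nonzero $f,f'\ge0$.

Put $\varepsilon=\sqrt{1+\lambda}-1$. The function $K_\lambda(r)=\dfrac{1-e^{-\varepsilon r}}{2\pi(e^{2r}-1)}$ decreases from $\varepsilon/4\pi$ to $0$, and
$$\langle(G_0-G_\lambda)f,g\rangle=\int_0^\infty I_R(f,g)\,|K_\lambda'(R)|\,dR.$$
Any bounded range of $R$ contributes $O(\lambda)$, which is negligible by Lemma 5.2. So the ratio of these integrals for $f$ and $f'$ converges as $\lambda\to0$. By Lemma 5.2, so does
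$$\frac{q_1\langle f,h_1\rangle\langle g,h_1\rangle+q_2\langle f,h_2\rangle\langle g,h_2\rangle}{q_1\langle f',h_1\rangle\langle g,h_1\rangle+q_2\langle f',h_2\rangle\langle g,h_2\rangle}.$$
By Lemma 5.1 we can choose $f,f'$ so that this is an injective Möbius function of $q_1/q_2$. That contradicts (8).

Hence two of the limit measures $\omega_{\nu_\sigma}$ are not proportional. Both have support $\Lambda\cap\mathbb C$, and they are determined by their values on open discs whose boundaries are null for both. So there are two such discs $E_1,E_2$ meeting $\Lambda$ on which their ratios differ. Theorem C completes the proof. ∎

## 6. Proof of Theorem E

Fix closed unit squares $Q_0,Q_1\subset\{|z|<20\}$ at distance at least $10$ from each other. Consider a group $W$ generated by reflections in the boundaries of disjoint closed discs contained in $Q_0\cup Q_1$.

For $w\ne1$, let $\rho(w)=\rho(w^{-1})$ be the radius of its isometric circle. Then $e^{-|w|}\asymp\rho(w)^2$ with absolute constants. The point $w\infty$ lies in the disc of the first letter of $w$. For a reduced product, the chain rule gives
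$$\rho(vw)=\frac{\rho(v)\rho(w)}{|v^{-1}\infty-w\infty|}.\tag{9}$$
So adding a letter at either end of a word decreases $\rho$. It divides $\rho$ by at least $10$ if the adjacent letter comes from the other square. Put $Z_s(W)=\sum_{w\ne1}\rho(w)^{2s}$.

Choose disjoint closed squares $Q^{(k)}\subset Q_{k\bmod2}$. We construct finitely generated groups $\{1\}=W_0\subset W_1\subset\cdots$, each with exponent less than $\delta$.

Given $W_{k-1}$, fix $s',s$ with $\delta(W_{k-1})<s'<s<\delta$. Let $l$ be the side of $Q^{(k)}$, and divide this square into $m^2$ equal squares. For $r\le l/3m$, let $W(m,r)$ be generated by $W_{k-1}$ and the reflections in the circles of radius $r$ about the $m^2$ centres $c_i$. This group is convex cocompact, and its exponent is continuous in $r$ by Bowen's formula. We need two estimates.

*(i) For $r=l/3m$ and large $m$, the exponent is at least $1$.* For $z$ in the $j$-th new disc,
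$$\sum_{i\ne j}r^2|c_i-z|^{-2}\ge c\log m>1.$$
So $Z_1=\infty$ by (9).

*(ii) There is $\varepsilon>0$, independent of $m$ and $r$, such that the exponent is at most $s$ whenever $m^2r^{2s}\le\varepsilon$.* Since $s<1$, for $z$ in any of the discs we have $\sum r^{2s}|c_i-z|^{-2s}\le Cm^2r^{2s}$, summed over the new discs not containing $z$. For $z$ in a new disc,
$$\sum_{1\ne v\in W_{k-1}}\rho(v)^{2s}|v^{-1}\infty-z|^{-2s}\le C.$$
By (9), the words with exactly $p$ new letters contribute at most $C'(C'\varepsilon)^p$ to $Z_s$. So $Z_s<\infty$ for small $\varepsilon$.

For large $m$ there is therefore a least $r_*$ at which the exponent equals $\delta$. Convex cocompact groups are of divergence type [Su], so $Z_\delta(W(m,r_*))=\infty$. By Fatou's lemma we can choose $r_k<r_*$ such that $W_k=W(m,r_k)$ satisfies
$$s<\delta(W_k)<\delta,\qquad Z_\delta(W_k)>k.$$
By (ii), $m^2>\varepsilon r_k^{-2s}$. On the other hand,
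$$A_k:=1+\#\{1\ne w\in W_{k-1}:\rho(w)\ge r_k/2\}=O(r_k^{-2s'}).$$
Since $r_k\le l/3m$, we can take $m=m_k$ so large that $m_k^2\ge kA_k$ and, for $k\ge2$, $r_k<r_{k-1}/10$.

Let $W=\bigcup W_k$, and let $\Gamma$ be its orientation-preserving subgroup. Then $Z_\delta(W)=\infty$. Also $\delta(W)=\sup\delta(W_k)\le\delta$, since the exponent is continuous along increasing unions [Su]. So $\Gamma$ has exponent $\delta$ and is of divergence type.

At most $A_k$ elements of $W$ have $\rho>r_k$, while at least $kA_k$ have $\rho=r_k$. Hence $N(R+1)/N(R)$ is unbounded.

Let $C_0=\{|z|=100\}$ and $\mathcal P=WC_0$. These circles lie in $\Omega$ and bound disjoint discs, so $\mathcal P$ is of finite type. For $w\neq1$, the circle $wC_0$ lies in the disc of the first letter of $w$. Its radius is between $\rho(w)^2/100$ and $\rho(w)^2/96$.

Let $E_i$ be the open unit neighbourhood of $Q_i$, and put $T_k=101/r_k^2$. The new generators give $N_{T_k}(\mathcal P,E_{k\bmod2})\ge m_k^2$.

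A circle $wC_0$ of curvature less than $T_k$ has $\rho(w)>r_k/2$. Suppose that $w$ begins in the other square and $w\notin W_{k-1}$. Then either $w$ contains a letter added after stage $k$, or it contains a letter of stage $k$ preceded by a change of square. In both cases $\rho(w)\le r_k/10$. Thus
$$N_{T_k}(\mathcal P,E_{k+1\bmod2})\le A_k\le m_k^2/k.$$
Letting $k\to\infty$ through even and odd values proves the theorem. ∎
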